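\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Pro}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\def\C{\mathbb C}
\def\R{\mathbb R}
\def\cM{\mathcal M}
\def\cO{\mathcal O}
\def\cR{\mathcal R}
\def\hol{\mathfrak{hol}}
\def\d{\partial}
\def\eps{\varepsilon}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}

\begin{document}

\title[Formal and smooth equivalence of CR structures]{Formal and smooth equivalence of real-analytic CR structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that two germs of real-analytic hypersurfaces in $\C^N$ are formally equivalent if and only if they are $C^\infty$ CR equivalent. Nothing is assumed about the dimension, the Levi form or the type. Thus every formal classification of real-analytic hypersurfaces is a smooth classification. The result was known at points of finite type and for $N=2$. It extends to any CR codimension, provided that the CR orbit has codimension at most one. It fails for orbits of codimension two and for nonintegrable almost CR structures. We also show that the divergence of a formal equivalence between holomorphically nondegenerate hypersurfaces comes from one system of ordinary differential equations, whose size is at most the number of infinitesimal automorphisms at nearby points. If there are none, every formal equivalence converges.
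\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The purpose of this paper is to find out how much a formal normal form says about a CR structure. Let $(M,p)$ and $(M',p')$ be germs of real-analytic generic submanifolds of $\C^N$ of the same dimension. Every real-analytic CR structure is locally of this kind. A \emph{formal equivalence} is an invertible formal holomorphic map $H\colon(\C^N,p)\to(\C^N,p')$ that pulls the defining functions of $M'$ back into the ideal generated by those of $M$. The Taylor series of a smooth CR-diffeomorphism is a formal equivalence \cite[\S1.7]{BER99}. Here and below, ``smooth'' means $C^\infty$. We are interested in the converse.

The approach to the equivalence problem begun by Poincar\'e \cite{Po07} is to normalize the Taylor series of the structure term by term. For Levi-nondegenerate hypersurfaces this was carried out by Chern and Moser \cite{CM74}, whose normal form converges. Zaitsev \cite{Za12} obtained formal normal forms without the integrability condition, and many other formal normal forms are surveyed in \cite{KKZ16}. By itself, a formal normal form decides only formal equivalence. In \cite{Za12} actual maps are controlled by a complete differential system, which requires nondegeneracy at the reference point.

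At degenerate points the answer depends on the \emph{CR orbit} $O$ of $p$. This is the germ of the submanifold of $M$ whose tangent spaces are spanned by the complex tangential vector fields and their iterated brackets. If $O$ is open in $M$, then $M$ is of \emph{finite type} at $p$. In that case Baouendi, Mir and Rothschild \cite{BMR02} proved that every formal equivalence agrees to any given order with a biholomorphic one. They also proved that it converges if $M$ is \emph{holomorphically nondegenerate}, i.e.\ if no nonzero germ of a holomorphic $(1,0)$ vector field is tangent to $M$. See also \cite{BER00,Me04}, and \cite{BRZ01} for points in general position on arbitrary submanifolds.

At points of infinite type, Kossovskiy and Shafikov \cite{KS16} found hypersurfaces that are formally but not biholomorphically equivalent. Kossovskiy, Lamel and Stolovitch \cite{KLS22} then proved that formally equivalent hypersurfaces in $\C^2$ are nevertheless smoothly CR equivalent. To our knowledge the question has remained open for every $N\ge3$. Our main result answers it.

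\begin{Thm}\label{main}
Two germs of real-analytic hypersurfaces in $\C^N$ are formally equivalent if and only if there is a germ of a smooth CR-diffeomorphism between them.
\end{Thm}

In a hypersurface every CR orbit has codimension at most one. Theorem~\ref{main} is therefore contained in the following statement.

\begin{Thm}\label{borel}
Let $H$ be a formal equivalence between germs $(M,p)$ and $(M',p')$ of real-analytic generic submanifolds of $\C^N$. Assume that the CR orbit $O$ of $p$ has codimension at most one in $M$. Then for every $j$ there is a germ of a smooth CR-diffeomorphism $h\colon(M,p)\to(M',p')$, real-analytic outside $O$, whose Taylor series agrees with $H$ up to order $j$. If $M$ is holomorphically nondegenerate, $h$ can be chosen with Taylor series equal to $H$.
\end{Thm}

The last assertion needs some nondegeneracy. On a product $M\times\C$, a divergent change of the last variable is not the Taylor series of any CR map.

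The proof also explains where divergence comes from. Denote by $\hol(M,q)$ the real Lie algebra of germs at $q$ of holomorphic vector fields whose real parts are tangent to $M$.

\begin{Thm}\label{structure}
In the setting of Theorem~\ref{borel}, let $O$ have codimension one. Assume that $\dim\hol(M,q)\le\kappa<\infty$ for all $q\in M\setminus O$ near $p$. Then in suitable holomorphic coordinates $(\xi,t)\in\C^{N-1}\times\C$ vanishing at $p$,
\begin{equation}\label{repr}
H(\xi,t)=\Phi(\xi,t,\hat x(t)),\qquad t^k\hat x'(t)=f(t,\hat x(t)),
\end{equation}
where $\Phi$ and $f$ are convergent, $k\ge1$, and $\hat x\in(t\R[[t]])^r$ with $0\le r\le\kappa$.
\end{Thm}

A finite bound $\kappa$ exists for every holomorphically nondegenerate hypersurface with $N\ge2$. More generally, it exists whenever $M$ is connected, holomorphically nondegenerate and of finite type at some point \cite{St96,BER98}.

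Neither the condition on the orbit nor integrability can be removed from Theorem~\ref{borel}.

\begin{Thm}\label{sharp}
In each of the following classes there are two real-analytic germs that are formally but not smoothly equivalent:
\begin{enumerate}
\item[(i)] generic submanifolds of codimension two in $\C^4$ that are Levi-nondegenerate and of finite type on a dense open set;
\item[(ii)] almost complex structures on $\R^8$;
\item[(iii)] almost CR structures of hypersurface type on $\R^9$.
\end{enumerate}
\end{Thm}

In particular, no extension of the formal normal forms of \cite{Za12} to all degenerate almost CR structures can decide smooth equivalence.

Let us describe how the proof differs from that in $\C^2$. The argument of \cite{KLS22} rests on the singular second order differential equation satisfied by the Segre varieties. For $N\ge3$ the Levi form of a hypersurface that is not Levi-flat may be degenerate everywhere, and such a second order system need not exist. We associate no differential equation with $M$. Instead, we first confine the divergence of $H$ to finitely many series in one variable (\S\ref{reduction}). This step follows the method of propagation along Segre sets from \cite{BER00,BMR02,Me04}, but replaces Artin's theorem by an approximation theorem of Denef and Lipshitz \cite{DL80}. We then show that all analytic differential relations among finitely many such series follow from one system of ordinary differential equations (\S\ref{one}). Every real solution of that system gives a CR map, and solutions with the right asymptotics on the two sides of $O$ fit together smoothly (\S\ref{construction}). Theorem~\ref{sharp} is proved in \S\ref{examples}.

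\section{Applications to the equivalence problem}

Call two germs \emph{equivalent to order $j$} if a local biholomorphism sends the first to a germ with the same $j$-jet as the second. Our first application says that the invariants of finite order are a complete system of smooth invariants.

\begin{Cor}
Two germs of real-analytic hypersurfaces in $\C^N$ are smoothly CR equivalent if and only if they are equivalent to every finite order.
\end{Cor}

\begin{proof}
Necessity follows by truncating the Taylor series. Conversely, let $E_j\ne\emptyset$ be the set of $j$-jets of equivalences to order $j$. It is a coset of the real algebraic group $A_j$ of $j$-jets preserving the $j$-jet of the first germ. The images of $A_l$ in $A_j$, for $l\ge j$, form a decreasing sequence of Lie subgroups with finitely many components. This sequence stabilizes, and hence so do the images of $E_l$ in $E_j$. The stable images form an inverse system of nonempty sets with surjective maps. An element of its limit is a formal equivalence, and Theorem~\ref{main} applies.
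\end{proof}

The second application concerns convergence. For earlier convergence results at points of infinite type in $\C^2$, see \cite{JL13,EKL22}.

\begin{Cor}
Let $H$ be a formal equivalence as in Theorem~\ref{structure}.
\begin{enumerate}
\item[(i)] If $\hol(M,q)=0$ for all $q\in M\setminus O$ near $p$, then $H$ converges.
\item[(ii)] In general, $H=\sum H_j(\xi)t^j$, where the $H_j$ are holomorphic on a common polydisc and satisfy $|H_j|\le C^{j+1}j!^{\,\theta}$ there, for some constants $C$ and $\theta$.
\end{enumerate}
\end{Cor}

\begin{proof}
In (i) we have $r=0$ in \eqref{repr}. For (ii), every formal solution of an analytic system $t^kx'=f(t,x)$ is multisummable, and in particular of Gevrey class \cite{Br92}. Substitution into a convergent series preserves Gevrey bounds.
\end{proof}

So the formal and the holomorphic classification of hypersurfaces can differ only if there are continuous symmetries at nearby points. We do not compute the additional holomorphic invariants that may arise in that case.

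\section{Coordinate setting}\label{setting}

For orbits of codimension zero, Theorem~\ref{borel} is the result of \cite{BMR02} quoted above. Until the end of \S\ref{construction} we assume that $O$ has codimension one and that $p=p'=0$. A bar over a power series conjugates its coefficients.

\subsection{Complexification}
Choose normal coordinates $Z=(z,w)\in\C^n\times\C^d$ for $M$, see \cite[\S4.2]{BER99}, and write $\zeta=(\chi,\tau)$. The complexification of $M$ is
$$
\cM=\{(Z,\zeta):w=Q(z,\zeta)\}=\{(Z,\zeta):\tau=\bar Q(\chi,Z)\},
$$
where $Q(z,0,\tau)=Q(0,\chi,\tau)=\tau$. We use primes for the corresponding objects of $M'$ and put $\rho'(Z',\zeta')=\tau'-\bar Q'(\chi',Z')$. The formal equivalence $H=(F,G)$ satisfies
\begin{equation}\label{map}
\rho'(H(Z),\bar H(\zeta))=0\ \text{ on }\cM,\qquad \det F_z(0)\ne0.
\end{equation}

For an integer $\ell$, to be fixed in \S\ref{reduction}, set
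$$
\sigma(Z')=\big(\d_{\chi'}^\alpha\bar Q'(0,Z')\big)_{|\alpha|\le\ell}.
$$
The manifold $M'$ is holomorphically nondegenerate if and only if $\sigma$ has generic rank $N$ for large $\ell$. This is also equivalent to the absence of nonzero formal holomorphic vector fields tangent to $M'$ \cite[Chapter XI]{BER99}. Hence $M'$ is holomorphically nondegenerate if and only if $M$ is.

\subsection{Chains starting on a transversal curve}\label{chains}
Call a holomorphic vector field on $\cM$ \emph{vertical} if it is tangent to the fibers of one of the projections $(Z,\zeta)\mapsto Z$ and $(Z,\zeta)\mapsto\zeta$. Let $\cO\subset\cM$ be the complexification of $O$, and let $m$ be its complex dimension. The tangent spaces of $\cO$ are spanned by the vertical fields and their brackets. In particular $\cO$ is a union of fibers, so $\cO=\{(Z,\zeta)\in\cM:Z\in X\}$ for a complex hypersurface $X\supset O$.

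Fix a real-analytic curve $\gamma\colon(\R,0)\to(M,0)$ transversal to $O$ and extend it holomorphically. Given vertical fields $V_1,V_2,\dots$, put
$$
\Gamma_j(s_1,\dots,s_j,t)=\exp(s_jV_j)\circ\dots\circ\exp(s_1V_1)\big(\gamma(t),\bar\gamma(t)\big).
$$
Then $\Gamma_j(\cdot,0)$ takes values in $\cO$. If it has generic rank $j<m$, some vertical field is not tangent to its image near a generic point, since the brackets span $T\cO$. By induction we can choose $V_1,\dots,V_m$ so that $\Gamma_m(\cdot,0)$ has generic rank $m$.

Now let $V_{m+j}=V_{m+1-j}$ for $1\le j\le m$. Put $\Gamma=\Gamma_{2m}$ and
$$
\Lambda=\{s\in\C^{2m}:s_{m+j}=-s_{m+1-j},\ 1\le j\le m\}.
$$
For $s\in\Lambda$ the flows cancel, so
\begin{equation}\label{return}
\Gamma(s,t)=(\gamma(t),\bar\gamma(t)),\qquad s\in\Lambda.
\end{equation}
Since flows are biholomorphic, $\Gamma(\cdot,0)$ has rank $m$ at a generic point of $\Lambda$.

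\subsection{Series that diverge in one variable only}
For a finite set of variables $s$, let $\cR_s\subset\C[[s,t]]$ be the ring of all series
$$
\Psi(s,\hat y(t)),\qquad \Psi\in\C\{s,y\},\quad \hat y\in(t\C[[t]])^e,\quad e\ge0.
$$
It contains $\C\{s,t\}$ and $\C[[t]]$. It is closed under conjugation, and under substitution of elements without constant term into convergent series.

If $\Psi(s,\hat y(t))$ is regular in one of the variables $s_i$, then $\Psi(s,y)$ is regular of the same order. Hence these rings inherit Weierstrass division from the convergent series. They form a Weierstrass system over the valuation ring $\C[[t]]$, see \cite[\S5]{DL80}. The approximation theorem \cite[Theorem 1.1]{DL80} for this system reads as follows; see also the survey \cite{Ro18}.

\begin{Thm}[Denef--Lipshitz]\label{DL}
Let $E$ be a finite tuple of elements of $\cR_{(s,Y)}$. Let $\hat Y$ be a tuple in $\C[[s,t]]$ with $\hat Y(0)=0$ and $E(s,\hat Y,t)=0$. Then for every $j$ there is a tuple $Y$ in $\cR_s$ that satisfies $E(s,Y,t)=0$ and agrees with $\hat Y$ up to order $j$.
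\end{Thm}

Unknowns that enter the equations polynomially may have nonzero constant terms, since these can be subtracted.

\section{Reduction to series in one variable}\label{reduction}

\subsection{Points with the same Segre variety}
Consider the ideal of $\C\{\chi',Y,Y^*\}$ generated by all $\chi'$-derivatives, of order $\ge0$, of the components of
$$
E(\chi')=\bar Q'(\chi',Y)-\bar Q'(\chi',Y^*).
$$
Fix $\ell$ so that the derivatives of order at most $\ell$ generate this ideal. If $M'$ is holomorphically nondegenerate, we also require that $\sigma$ have generic rank $N$.

\begin{Lem}\label{same}
Let $A$ be a quotient of a ring of formal power series, and let $Y,Y^*,\chi^0$ have entries in its maximal ideal. If the derivatives of $E\in A[[\chi']]^d$ of order at most $\ell$ vanish at $\chi^0$, then $E=0$. In particular, $\sigma(Y)=\sigma(Y^*)$ if and only if $E=0$.
\end{Lem}

\begin{proof}
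By the choice of $\ell$, all derivatives of $E$ vanish at $\chi^0$. Translation by $\chi^0$ is an automorphism of $A[[\chi']]$, so $E=0$. The last assertion is the case $\chi^0=0$.
\end{proof}

The lemma gives two replacement rules over $A$. If $\sigma(Y)=\sigma(Y^*)$, then $Y$ may be replaced by $Y^*$ in any relation $\rho'(Y,\zeta')=0$. If $\bar\sigma(Y)=\bar\sigma(Y^*)$, the same holds for any relation $\rho'(Z',Y)=0$, because $\rho'$ and $w'-Q'(z',\zeta')$ generate the same ideal.

\subsection{Propagation along chains}
Put $R=\sigma\circ H$.

\begin{Lem}\label{transfer}
Let $(Z_0(s,t),\zeta_0(s,t))$ be a holomorphic map germ into $\cM$ vanishing at $0$. Then $(\d^\beta R)(Z_0)$ has components in $\cR_s$ for all $\beta$ if and only if the same is true of $(\d^\beta\bar R)(\zeta_0)$.
\end{Lem}

\begin{proof}
By conjugation it suffices to prove the ``if'' part. Introduce variables $a\in\C^N$ and $b\in\C^n$, and put
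$$
Z=Z_0+a,\qquad \zeta=\big(\chi_0+b,\ \bar Q(\chi_0+b,Z_0+a)\big).
$$
Then $(Z,\zeta)\in\cM$, and $\zeta=\zeta_0$ for $a=b=0$. Fix $j$ and let $\mathfrak a=(a)^{j+1}+(b)^{\ell+1}$. Consider the congruences
\begin{equation}\label{trunc}
\bar\sigma(L)\equiv\bar R(\zeta),\qquad \rho'(K,L)\equiv0\pmod{\mathfrak a}
\end{equation}
for $\C^N$-valued polynomials $K(a)$ and $L(a,b)$ of degree at most $j$ in $a$ and at most $\ell$ in $b$. The unknowns are their coefficients, which are series in $(s,t)$.

By hypothesis, the Taylor coefficients of $\bar R(\zeta)$ in $(a,b)$ lie in $\cR_s$. So \eqref{trunc} is a finite system to which Theorem~\ref{DL} applies. By \eqref{map}, the truncations of $H(Z)$ and $\bar H(\zeta)$ form a formal solution. Hence there is a solution $K,L$ with coefficients in $\cR_s$ and with the same value at $(s,t)=0$.

The first congruence allows us to replace $L$ by $\bar H(\zeta)$ in the second. Comparing the result with \eqref{map}, we get
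\begin{equation}\label{agree}
\bar Q'(\bar F(\zeta),K)\equiv\bar Q'(\bar F(\zeta),H(Z))\pmod{\mathfrak a}.
\end{equation}
Let $A=\C[[s,t,a]]/(a)^{j+1}$. Neither $K$ nor $H(Z)$ depends on $b$, so we may regard them as vectors over $A$. Write $\bar F(\zeta)=\chi^0+\vartheta(b)$ in $A[[b]]^n$ with $\vartheta(0)=0$. By \eqref{map}, $\vartheta$ has invertible linear part. Thus \eqref{agree} says that $\bar Q'(\cdot,K)$ and $\bar Q'(\cdot,H(Z))$ have the same derivatives of order at most $\ell$ at $\chi^0$.

Lemma~\ref{same} now gives $R(Z_0+a)=\sigma(K)$ over $A$. The coefficients of the right-hand side in $a$ lie in $\cR_s$, and $j$ was arbitrary.
\end{proof}

Both conditions of Lemma~\ref{transfer} hold for $\Gamma_0$, where only series in $t$ occur. In passing from $\Gamma_j$ to $\Gamma_{j+1}$, one of the components $Z,\zeta$ does not change. So one condition persists, and then the other does too. Denoting the first component of $\Gamma$ by $Z(s,t)$, we conclude that
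\begin{equation}\label{along}
R(Z(s,t))=\Psi(s,\hat y(t))
\end{equation}
with $\Psi$ convergent and $\hat y(0)=0$.

\subsection{Return to the ambient space}
Choose a small $s^0\in\Lambda$ at which $\Gamma(\cdot,0)$ has rank $m$. By \eqref{return}, $Z(\lambda s^0,0)=0$ for $|\lambda|<2$. Therefore
$$
R(Z(\lambda s^0+s,t))-\Psi(\lambda s^0+s,\hat y(t))
$$
is a well-defined formal series in $(s,t)$ whose coefficients are holomorphic for $|\lambda|<2$. By \eqref{along} they vanish to infinite order at $\lambda=0$. Hence they vanish at $\lambda=1$.

The differential of $Z(\cdot,0)$ at $s^0$ maps onto $T_0X$. Let $\xi$ range over an $(N-1)$-dimensional subspace of $\C^{2m}$ on which this differential is injective. Since $Z(s^0,t)=\gamma(t)$ is transversal to $X$, the map $(\xi,t)\mapsto Z(s^0+\xi,t)$ defines holomorphic coordinates on $\C^N$. In these coordinates
\begin{equation}\label{coord}
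\gamma(t)=(0,t),\qquad O\subset X=\{t=0\},
\end{equation}
and $R=\Psi(s^0+\xi,\hat y(t))$ has components in $\cR_\xi$.

\begin{Pro}\label{inR}
For every $j\ge1$ there is a formal equivalence $H^*$ from $M$ to $M'$ that has components in $\cR_\xi$ and agrees with $H$ up to order $j$. If $M$ is holomorphically nondegenerate, then $H$ itself has components in $\cR_\xi$.
\end{Pro}

\begin{proof}
The equation $\sigma(Y)=R$ has the formal solution $H$. Theorem~\ref{DL} gives a solution $H^*$ with components in $\cR_\xi$ and the same $j$-jet. Applying both replacement rules to \eqref{map}, we see that $H^*$ sends $M$ into $M'$.

In the nondegenerate case, choose $N$ components $\sigma^0$ of $\sigma$ whose Jacobian determinant $\delta$ is not identically zero. Write $\sigma^0(Y^*)-\sigma^0(Y)=B(Y^*,Y)(Y^*-Y)$ with $\det B(Y,Y)=\delta(Y)$. Then $B(H^*,H)(H^*-H)=0$. The determinant of $B(H^*,H)$ agrees up to order $j$ with $\delta\circ H\ne0$. For large $j$ it is nonzero, and then $H^*=H$.
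\end{proof}

\section{Differential relations among series in one variable}\label{one}

This section is independent of CR geometry.

\subsection{Analytic dependence}
For $a\in\R[[t]]$ write $a=T_ka+t^ka_{[k]}$, where $T_ka$ is the Taylor polynomial of degree at most $k$. Then $a_{[k]}(0)=0$, and $a_{[k]}=t(c+a_{[k+1]})$ for a constant $c$. For $B\subset\R[[t]]$, let $\langle B\rangle$ be the set of all series
$$
\varphi(t,b_{[k]}),
$$
where $b$ is a finite tuple from $B$, $k\ge0$, and $\varphi$ is real and convergent. In such a representation $k$ can always be increased.

The set $\langle B\rangle$ is a ring, closed under substitution into convergent series. It is also closed under division by $t$ whenever the quotient is a power series. Indeed, $\varphi(t,t(c+b_{[k+1]}))-\varphi(0)$ is $t$ times a convergent series in $(t,b_{[k+1]})$. It follows that $\langle\langle B\rangle\rangle=\langle B\rangle$ and that
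\begin{equation}\label{deriv}
a\in\langle B\rangle\ \Longrightarrow\ a'\in\langle B\cup B'\rangle,
\end{equation}
where $B'$ is the set of derivatives of the elements of $B$.

Call a linearly ordered family in $\R[[t]]$ \emph{free} if no member lies in the closure $\langle\cdot\rangle$ of its predecessors. From any well-ordered list we can \emph{extract} a free family with the same closure, by keeping the members that are not in the closure of their predecessors. The next lemma rests on the usual Hensel--Tougeron argument.

\begin{Lem}\label{free}
Let $b$ be a finite free family. If $\Psi$ is a complex convergent series and $\Psi(t,b_{[k]})=0$ for some $k$, then $\Psi=0$.
\end{Lem}

\begin{proof}
We may assume that $\Psi$ is real. We use induction on the length of $b$, the case of the empty family being trivial. Write $b=(b^-,a)$ and put $P(Y)=\Psi(t,b^-_{[k]},Y)\in\R[[t,Y]]$. If $P=0$, the induction hypothesis applies to each coefficient of $\Psi$ in $Y$, and $\Psi=0$.

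Suppose that $P\ne0$, and put $c=a_{[k]}$. After replacing $P$ by one of its $Y$-derivatives, we may assume that $P(c)=0$ and that $P_Y(c)$ has finite order $e$. For $j>e$ we have
$$
P(T_jc+t^jV)=P(T_jc)+t^jP_Y(T_jc)V+t^{2j}V^2\,\Theta(t,b^-_{[k]},V)
$$
with $\Theta$ convergent. Here $P_Y(T_jc)$ has order $e$. Substituting $V=c_{[j]}$ shows that $P(T_jc)$ has order greater than $j+e$. Dividing by $t^{j+e}$, we see that $c_{[j]}$ solves
$$
\alpha+\beta V+t^{j-e}V^2\,\Theta(t,b^-_{[k]},V)=0,
$$
where $\alpha,\beta\in\langle b^-\rangle$, $\alpha(0)=0$ and $\beta(0)\ne0$. By the implicit function theorem, $c_{[j]}$ is a convergent series in $t$, $b^-_{[k]}$, $\alpha$ and $\beta-\beta(0)$. Hence $a\in\langle b^-\rangle$, which contradicts freeness.
\end{proof}

\subsection{A complete system of relations}
Let $\Delta\subset\C_t\times\C^r_x$ be a polydisc centered at $0$. A \emph{differential polynomial} on $\Delta$ is a polynomial $P$ in $x',x'',\dots$ whose coefficients are holomorphic on $\Delta$. We write $P[x]$ for its value on a function or a formal series $x(t)$.

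\begin{Pro}\label{system}
Let $a$ be a finite tuple in $\R[[t]]$, and let $\hat y$ be a finite tuple in $\langle a\rangle$. There are a tuple $b=(b_1,\dots,b_r)$ of derivatives, of order $\ge0$, of entries of $a$, integers $k\ge1$ and $0\le r_0\le r$, and real convergent series $\varphi$ and $f_i$ with the following properties.
\begin{enumerate}
\item[(i)] The tuple $\hat x=b_{[k]}$ satisfies $\hat y=\varphi(t,\hat x)$ and solves
\begin{equation}\label{ode}
t^kx_i'=f_i(t,x),\qquad 1\le i\le r_0.
\end{equation}
\item[(ii)] Let the $f_i$ converge on $\Delta$, and let $P$ be a differential polynomial on $\Delta$ with $P[\hat x]=0$. Then $P[x]=0$ for every holomorphic solution $x$ of \eqref{ode} whose graph lies in $\Delta$.
\end{enumerate}
\end{Pro}

\begin{proof}
Order the derivatives $a_i^{(j)}$ first by $j$ and then by $i$, and extract a free family $B$. By \eqref{deriv}, if $a_i^{(j)}$ is discarded, so is $a_i^{(j+1)}$. Thus $B$ consists of the $a_i^{(j)}$ with $j<n_i$, for certain $0\le n_i\le\infty$.

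Choose $l$ greater than all finite $n_i$, and let $b$ consist of the members of $B$ with $j\le l$. Every $a_i^{(j)}$ with $j\le l$ lies in $\langle b\rangle$. Number $b$ so that $b_{r_0+1},\dots,b_r$ are its members with $j=l$. All derivatives of these belong to $B$, while $b_i'\in\langle b\rangle$ for $i\le r_0$. For large $k$, both $\hat y$ and the series $b_i'$ with $i\le r_0$ are convergent series in $t$ and $\hat x=b_{[k]}$. Differentiating $b_i=T_kb_i+t^k\hat x_i$ gives (i).

For (ii), use \eqref{ode} and its derivatives to eliminate from $P$ all $x_i^{(j)}$ with $i\le r_0$ and $j\ge1$. After multiplication by a power of $t$, we obtain a polynomial $\tilde P$ in the variables $x_i^{(j)}$ with $i>r_0$ and $j\ge1$. Its coefficients are holomorphic on $\Delta$, and $\tilde P[\hat x]=0$. It suffices to show that $\tilde P=0$.

The difference $(b_i^{(j)})_{[k]}-\hat x_i^{(j)}$ is an affine combination of $\hat x_i,\dots,\hat x_i^{(j-1)}$ with coefficients in $\R[t,t^{-1}]$. This defines an invertible triangular change of the variables of $\tilde P$ that leaves $t$ and $x$ unchanged. After this change and another multiplication by a power of $t$, the identity $\tilde P[\hat x]=0$ becomes a convergent relation among $t$ and finitely many series $c_{[k]}$ with $c\in B$. By Lemma~\ref{free} this relation is trivial, so $\tilde P=0$.
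\end{proof}

\subsection{Real solutions in sectors}
By a \emph{sector} we mean a set $S=\{0<|t|<\eps,\ |\arg t|<\eps\}$. A holomorphic function on $S$ is \emph{real} if it is real on $S\cap\R$, and \emph{flat} if it is $O(|t|^\nu)$ for every $\nu$.

The existence of solutions with a given asymptotic expansion is classical, see \cite{Ma74,RS89}. We need solutions that are both holomorphic and real, so we include a proof by the classical method.

\begin{Pro}\label{sector}
Let $\hat x\in(t\R[[t]])^r$ solve a system \eqref{ode} with real convergent $f_i$. Then on some sector there is a real holomorphic solution with asymptotic expansion $\hat x$.
\end{Pro}

\begin{proof}
The Borel--Ritt theorem gives a holomorphic function $x^0$ on a sector with expansion $\hat x$. Averaging it with $\overline{x^0(\bar t)}$ makes it real. We look for $x=x^0+(y,0)$, where $y$ is flat and has $r_0$ components. In the variable $s$ given by $t=e^{-s}$, the system becomes
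\begin{equation}\label{pert}
Ly:=\frac{dy}{ds}-A(t)y=g_0(t)+\Pi(t,y).
\end{equation}
Here $t^kA$ has an asymptotic expansion, $g_0$ is flat, $\Pi(t,0)=0$, and $|\Pi_y|\le C|t|^{-k}|y|$ for small $y$. All these data are real.

By the Hukuhara--Turrittin theorem \cite[Theorem 19.1]{Wa65}, on a smaller sector the equation $Ly=0$ has a fundamental matrix $P\operatorname{diag}(e^{\lambda_i})$ with the following properties. Both $P$ and $P^{-1}$ are $O(|t|^{-\mu})$ for some $\mu\ge0$, and the $\lambda_i$ are polynomials without constant term in a root of $1/t$.

Consider the convex region
$$
D=\{s:\Re s\ge s_0,\ |\Im s|\le\min(\delta,\beta(\Re s-s_0))\}.
$$
We first choose $\beta>0$ small, then $\delta>0$ small, and then $s_0>0$ large. Let $\mathcal B_\nu$ be the Banach space of continuous functions on $D$ that are holomorphic in the interior and have finite norm $\|g\|_\nu=\sup|t|^{-\nu}|g|$.

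For each $\lambda=\lambda_i$, either $\lambda=0$ or $d\lambda/ds=ce^{as}(1+o(1))$ with $a>0$ and $c\ne0$. Define a right inverse of $d/ds-d\lambda/ds$ by
$$
(K_\lambda g)(s)=\int_{s_*}^se^{\lambda(s)-\lambda(s')}g(s')\,ds',
$$
where $s_*$ and the path are chosen as follows.

If $\lambda=0$ or $\Re c>0$, join $s$ to $s_*=\infty$ horizontally. If $c=\mp i|c|$, leave $s$ in the direction $1\pm i\beta$ until the edge $\Im s'=\pm\delta$ is reached, and follow that edge to $s_*=\infty$. In these cases $\Re\lambda$ does not decrease along the path from $s$ to $\infty$. For the second path this follows from $\sin(\arctan\beta-a\delta)>0$ and $\sin a\delta>0$. Hence $\|K_\lambda g\|_\nu\le2\|g\|_\nu$ for $\nu\ge1$.

If $\Re c<0$, take the segment from $s_*=s_0$ to $s$. Along it, the derivative of $\Re\lambda$ with respect to $\Re s'$ is at most $-c_1e^{a\Re s'}$, with a constant $c_1>0$. Therefore
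$$
|e^{\lambda(s)-\lambda(s')}|\le C_\nu e^{-(\nu+1)\Re(s-s')},\qquad
C_\nu=\exp\int_0^\infty(\nu+1-c_1e^{a\eta})_+\,d\eta,
$$
and $\|K_\lambda g\|_\nu\le2C_\nu\|g\|_\nu$.

Thus $K=P\operatorname{diag}(K_{\lambda_i})P^{-1}$ is a right inverse of $L$. For each $\nu\ge1$ it maps $\mathcal B_{\nu+2\mu}$ to $\mathcal B_\nu$, with a bound independent of $s_0$. Since $L$ is real and $D$ is symmetric, the operator
$$
(K^{\R}g)(s)=\tfrac12\big((Kg)(s)+\overline{(Kg)(\bar s)}\big)
$$
is a right inverse of $L$ on real functions. It has real values and satisfies the same bounds.

Put $\nu=k+2\mu+1$. On the unit ball of $\mathcal B_\nu$ we have
$$
\|\Pi(t,y)-\Pi(t,\tilde y)\|_{\nu+2\mu}\le Ce^{-s_0}\|y-\tilde y\|_\nu,
$$
and $\|g_0\|_{\nu+2\mu}\to0$ as $s_0\to\infty$. So for large $s_0$ the map $y\mapsto K^\R(g_0+\Pi(t,y))$ is a contraction of the set of real elements of this ball. Its fixed point $y$ solves \eqref{pert}.

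If $y\in\mathcal B_{\nu'}$ with $\nu'\ge\nu$, the fixed point equation gives $y\in\mathcal B_{2\nu'-k-2\mu}\subset\mathcal B_{\nu'+1}$. Hence $y$ is flat. Finally, the image of $D$ in the $t$-plane contains a sector.
\end{proof}

\section{Construction of CR-diffeomorphisms}\label{construction}

\subsection{Maps given by solutions}
Let $H^*$ be as in Proposition~\ref{inR}, with $H^*=H$ in the holomorphically nondegenerate case. Splitting the series in $t$ into real and imaginary parts, we can write $H^*=\Psi(\xi,t,\hat y(t))$ with $\Psi$ convergent, $\hat y$ real and $\hat y(0)=0$. Apply Proposition~\ref{system} with any tuple $a$ whose closure contains $\hat y$. We obtain
$$
H^*(\xi,t)=\Phi(\xi,t,\hat x(t)),
$$
where $\Phi$ is convergent and $\hat x$ solves \eqref{ode}. For a holomorphic function $x$ put $H_x(\xi,t)=\Phi(\xi,t,x(t))$.

Choose a real-analytic parametrization $\iota(u,v)$ of $M$, with $(u,v)\in\R^m\times\R$, such that $\iota(0,v)=\gamma(v)$ and $O=\{v=0\}$. By \eqref{coord}, its $t$-component has the form
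\begin{equation}\label{thin}
t(u,v)=v\,e(u,v),\qquad e(0,v)=1.
\end{equation}

\begin{Lem}\label{maps}
There is a polydisc $\Delta$ with the following property. Let $x$ be a holomorphic solution of \eqref{ode} near a real point $t_0$, real on the real axis and with graph in $\Delta$. Then $H_x$ sends a neighborhood of $\gamma(t_0)$ in $M$ into $M'$.
\end{Lem}

\begin{proof}
Since $x$ is real, $\overline{H_x(\xi,t)}=\bar\Phi(\bar\xi,\bar t,x(\bar t))$. For $u=0$ we have $\xi=0$ and $t=\bar t=v$. The chain rule therefore gives
$$
\d_u^\alpha\,\rho'\big(H_x\circ\iota,\overline{H_x\circ\iota}\big)\big|_{u=0}=P_\alpha[x](v),
$$
where the $P_\alpha$ are tuples of differential polynomials. Their coefficients are built from derivatives of finitely many fixed convergent series. So they are holomorphic on a polydisc $\Delta$ that does not depend on $\alpha$. We shrink $\Delta$ so that the $f_i$ converge on it.

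The same computation applies to $\hat x$. As $H^*$ sends $M$ into $M'$, it gives $P_\alpha[\hat x]=0$. By Proposition~\ref{system}(ii), $P_\alpha[x]=0$ for all $\alpha$. Hence the real-analytic function $\rho'(H_x\circ\iota,\overline{H_x\circ\iota})$ vanishes near $(0,t_0)$.
\end{proof}

\subsection{Proof of Theorem~\ref{borel}}
Apply Proposition~\ref{sector} in the variables $t$ and $-t$. This gives a real solution $x$ of \eqref{ode} on $S\cup(-S)$ with expansion $\hat x$. After shrinking $S$, the graph of $x$ lies in $\Delta$, and Cauchy's estimates give
\begin{equation}\label{limits}
x^{(l)}(t)\to\hat x^{(l)}(0)\quad\text{as }t\to0\text{ in }S\cup(-S),\qquad l\ge0.
\end{equation}

By \eqref{thin}, for $(u,v)$ in a small box $U$ around $0$ we have $t(u,v)\in\pm S$ whenever $\pm v>0$. So $h=H_x\circ\iota$ is defined, real-analytic and CR on the two connected sets $U\cap\{\pm v>0\}$. By Lemma~\ref{maps} and analytic continuation, it maps both sets into $M'$.

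Every partial derivative of $x(t(u,v))$ is a linear combination of the functions $x^{(l)}(t(u,v))$ with coefficients that are real-analytic on $U$. By \eqref{limits}, it extends continuously across $\{v=0\}$. Hence $x(t(u,v))$ extends to a smooth function on $U$, whose Taylor series at $0$ is $\hat x(t(u,v))$.

Thus $h$ extends to a smooth map on $U$ with Taylor series $H^*\circ\iota$. By continuity it is CR and takes values in $M'$. Its differential at $0$ is injective, so it is a germ of a CR-diffeomorphism. This proves Theorem~\ref{borel}, and with it Theorem~\ref{main}. \qed

\subsection{Proof of Theorem~\ref{structure}}
If a nonzero holomorphic $(1,0)$ field were tangent to $M$ near $0$, all its holomorphic multiples would lie in $\hol(M,q)$. So $M$ is holomorphically nondegenerate, and $H=\Psi(\xi,t,\hat y(t))$ as above.

We first arrange that $\hat x$ can be read off from $H$. List the real and imaginary parts of the components of all the series $\d_\xi^\alpha H(0,t)$, followed by the entries of $\hat y$. Extract a free family $B_1\cup B_2$, where $B_1$ comes from the first part of the list. For some finite tuples $a$ in $B_1$ and $a^*$ in $B_2$, and some $l$, we have
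$$
H=\tilde\Psi(\xi,t,a_{[l]},a^*_{[l]})
$$
with $\tilde\Psi(\xi,t,Y,Y^*)$ convergent.

Let $\psi(t,Y,Y^*)$ be the real or imaginary part of a component of $\d_\xi^\alpha\tilde\Psi(0,t,Y,Y^*)$. Then $\psi(t,a_{[l]},a^*_{[l]})\in\langle B_1\rangle$. Write this as a convergent relation among the series $c_{[l']}$, with $c\in B_1\cup B_2$ and a common $l'\ge l$. Lemma~\ref{free} shows that
$$
\psi\big(t,\ \pi(t)+t^{l'-l}Y,\ \pi^*(t)+t^{l'-l}Y^*\big)
$$
is independent of $Y^*$, for certain polynomials $\pi,\pi^*$ vanishing at $0$. Thus $\psi_{Y^*}$ vanishes on an open set, and hence identically. It follows that $\tilde\Psi$ does not depend on $Y^*$.

Now apply Proposition~\ref{system} to this tuple $a$ and to $\hat y=a_{[l]}$. Each $b_i$ is then the real or imaginary part of a partial derivative of a component of $H$, restricted to $\xi=0$. Write this as $b_i=\mathcal D_iH$, where $\mathcal D_i$ is real-linear. For real $x$ and real $t$, the identity
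\begin{equation}\label{recover}
T_kb_i+t^kx_i=\mathcal D_iH_x
\end{equation}
expresses the vanishing of a differential polynomial. It holds for $\hat x$. By Proposition~\ref{system}(ii) it holds for all real solutions of \eqref{ode} with graph in a small polydisc.

Let $x$ be the solution on $S$ given by Proposition~\ref{sector}. For small $t_0>0$, the map $H_x$ is biholomorphic near $q=\gamma(t_0)\in M\setminus O$. Let $x^\eps$ be a real-analytic family of real solutions near $t_0$ with $x^0=x$, and put $\dot x=\d_\eps x^\eps|_{\eps=0}$. By Lemma~\ref{maps},
$$
\eta=\d_\eps\big(H_x^{-1}\circ H_{x^\eps}\big)\big|_{\eps=0}\in\hol(M,q).
$$
By \eqref{recover}, $\dot x_i=t^{-k}\mathcal D_i(dH_x\cdot\eta)$. So all variations $\dot x$ lie in a linear image of $\hol(M,q)$, which has dimension at most $\kappa$.

The system \eqref{ode} is regular at $t_0$. We may therefore prescribe arbitrary real polynomials as $\dot x_i$ for $i>r_0$, and arbitrary real values $\dot x_i(t_0)$ for $i\le r_0$. The first freedom forces $r_0=r$, and the second gives $r\le\kappa$. \qed

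\section{Orbits of codimension two and nonintegrable structures}\label{examples}

We prove Theorem~\ref{sharp}. All the examples come from the Euler equation
\begin{equation}\label{euler}
3y-w^2y'=\eps w,\qquad \eps\in\{0,1\}.
\end{equation}
For $\eps=1$ its only formal solution is the divergent series
$$
\hat y=\sum_{j\ge1}3^{-j}(j-1)!\,w^j.
$$
The idea of building hypersurfaces from an equation with an irregular singularity is due to \cite{KS16}.

\subsection{Two hypersurfaces in $\C^2$}
Put $\omega(u,v)=u/(1+iuv)$. Define $\cM_\eps\subset\C^2_{z,w}\times\C^2_{\chi,\tau}$ near $0$ by $w=\omega(u,v)$, $\tau=\omega(u,-v)$ and
\begin{equation}\label{Meps}
(1+z)e^{3iv}-(1+\chi)e^{-3iv}+i\eps\int_{-v}^v\omega(u,s)e^{3is}\,ds=2i\sin^3v.
\end{equation}
This equation determines $v$ as a holomorphic function of $(z,\chi,u)$, which is real when $\chi=\bar z$ and $u$ is real. So $\cM_\eps$ is the complexification of a real-analytic hypersurface $M_\eps\subset\C^2$.

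Since $\d_s\omega(u,s)=-i\omega^2$, the term containing the integral in \eqref{Meps} equals $y(w)e^{3iv}-y(\tau)e^{-3iv}$ for any solution $y$ of \eqref{euler}, formal or not. This has two consequences. First, $H(z,w)=(z+\hat y(w),w)$ is a formal equivalence from $M_1$ to $M_0$. Second, for an actual solution $y$ near $w_0>0$, the functions
$$
A=(1+z+y(w))e^{3/w},\qquad B=e^{1/w}
$$
and the same functions $A^*,B^*$ of $(\chi,\tau)$ are coordinates near $(0,w_0,0,w_0)$ in which $\cM_\eps$ is the cubic
\begin{equation}\label{cubic}
\frac{A-A^*}{2i}=\Big(\frac{B-B^*}{2i}\Big)^3.
\end{equation}

By a \emph{symmetry} of $\cM_\eps$ we mean a germ at $0$ of a holomorphic vector field $\eta(Z)\d_Z+\eta^*(\zeta)\d_\zeta$ tangent to $\cM_\eps$. The field $w^2\d_w+\tau^2\d_\tau$ is a symmetry of $\cM_0$.

\begin{Lem}\label{nosym}
The only symmetry of $\cM_1$ is zero.
\end{Lem}

\begin{proof}
Let $y$ be a solution of \eqref{euler} on a sector with expansion $\hat y$. In the coordinates above, a symmetry has the form $a\d_A+b\d_B+a^*\d_{A^*}+b^*\d_{B^*}$. It is tangent to the Levi-degenerate locus $\{A=A^*,\ B=B^*\}$ of \eqref{cubic}. So $a^*$ and $b^*$ are the same functions as $a$ and $b$.

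Parametrize \eqref{cubic} by $A,A^*=A_0\pm iV^3$ and $B,B^*=B_0\pm iV$. As an identity of power series in $V$, tangency reads
$$
\sin(V\d_B+V^3\d_A)\,a=3V^2\sin(V\d_B+V^3\d_A)\,b.
$$
The coefficients of $V$, $V^3$ and $V^5$ give in turn $a_B=0$, $a_A=3b_B$ and $b_A=0$. Hence $a=3c_0A+c_1$ and $b=c_0B+c_2$ with complex constants $c_i$.

The $w$-component of the symmetry is then $-w^2(c_0+c_2e^{-1/w})$. It is holomorphic at $0$, so $c_2=0$. The $z$-component is now $c_0w^2y'+c_1e^{-3/w}$. Its expansion $c_0w^2\hat y'$ must converge, so $c_0=0$, and then $c_1=0$.
\end{proof}

In particular, $M_0$ and $M_1$ are not biholomorphically equivalent, although they are smoothly CR equivalent.

\subsection{Proof of Theorem~\ref{sharp}(i)}
Put
$$
\tilde M_\eps=\{(Z,Z^*)\in\C^2\times\C^2:(Z,\overline{Z^*})\in\cM_\eps\}.
$$
These are generic submanifolds of codimension two, and $(H,H)$ is a formal equivalence from $\tilde M_1$ to $\tilde M_0$.

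Identify $\tilde M_\eps$ with the real manifold underlying $\cM_\eps$, and let $I$ be the complex structure of $\cM_\eps$. The complex tangent bundle of $\tilde M_\eps$ is $E=E_1\oplus E_2$, where $E_1=\ker d\zeta$ and $E_2=\ker dZ$. Its CR structure $J$ equals $I$ on $E_1$ and $-I$ on $E_2$. By \eqref{cubic}, $E$ is a holomorphic contact distribution on a dense open set. For sections $e_i$ of $E_i$ we have
$$
[e_1+e_2,J(e_1+e_2)]\equiv-2I[e_1,e_2]\pmod E.
$$
So on that set $\tilde M_\eps$ is Levi-nondegenerate and of finite type, and the null cone of its Levi form is $E_1\cup E_2$.

Consider a smooth local flow of CR-diffeomorphisms of $\tilde M_\eps$. On the contact locus it preserves the null cone, and hence each of $E_1$ and $E_2$. Therefore it preserves $I|_E$ and the bundle $E^{1,0}$ of vectors of type $(1,0)$ for $I$. Hence it preserves $E^{1,0}+[E^{1,0},E^{1,0}]=T^{1,0}\cM_\eps$. By continuity, the flow is $I$-holomorphic and preserves $E_1$ and $E_2$ everywhere. So it is generated by a symmetry of $\cM_\eps$.

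By Lemma~\ref{nosym}, $\tilde M_1$ has no nonzero germ at $0$ of a smooth infinitesimal CR automorphism. The manifold $\tilde M_0$ has one, given by $w^2\d_w+\tau^2\d_\tau$. The two germs are therefore not smoothly CR equivalent. \qed

\subsection{Proof of Theorem~\ref{sharp}(ii) and (iii)}
On $\C^4$ with coordinates $(z,w,s_1,s_2)$, let $J_\eps$ be the almost complex structure whose $(0,1)$ bundle is spanned by
$$
\d_{\bar z},\quad \d_{\bar w},\quad \d_{\bar s_1},\quad \d_{\bar s_2}+\bar s_1\eta_\eps,
\qquad \eta_\eps=w^2\d_w+(3z+\eps w)\d_z.
$$
By \eqref{euler}, the formal map $(z+\hat y(w),w,s)$ sends $\eta_1$ to $\eta_0$, and hence $J_1$ to $J_0$. On $(0,1)$ vectors the non-integrability tensor is $(d\bar s_1\wedge d\bar s_2)\otimes\eta_\eps$. Its zero set $\Sigma=\{z=w=0\}$ is preserved by any smooth equivalence.

Let $Y\supset\Sigma$ be a germ of a smooth almost complex submanifold of real codimension two. It projects submersively to the $s$-space. Taking brackets of its $(0,1)$ vector fields, we find that $\eta_\eps$ is tangent to $Y$. So $Y\cap\{s=0\}$ is a smooth holomorphic curve through $0$ that is invariant under $\eta_\eps$.

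For $\eps=1$ this curve cannot be a graph $z=\varphi(w)$, because $-\varphi$ would be a convergent solution of \eqref{euler}. Hence every such $Y$ has tangent space $\{dw=0\}$ at $0$. For $\eps=0$, both $\{z=0\}$ and $\{w=0\}$ are such submanifolds, and their tangent spaces differ. So $J_0$ and $J_1$ are not smoothly equivalent at $0$. This proves (ii).

For (iii), take $\C^4\times\R$ with the distribution $T\C^4$ and the structures $J_\eps$ on it. These are formally equivalent. A CR-diffeomorphism between them fixing $0$ would preserve the leaf $\C^4\times\{0\}$, which contradicts (ii). \qed

\end{document}
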